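\documentclass[11pt,a4paper]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}
\setlist{noitemsep}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\title{Three-in-a-Tree in Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The three-in-a-tree problem asks whether three given vertices of a graph lie in a common induced tree. For a graph with $n$ vertices and $m$ edges, Chudnovsky and Seymour [\emph{Combinatorica} 2010] solved it in $O(mn^2)$ time. Lai, Lu, and Thorup [STOC 2020] brought the time down to $O(m\log^2 n)$ and asked whether it can be reduced further.

We give a deterministic algorithm with the optimal running time $O(m+n)$. It handles any number of terminals and certifies its answer within the same bound: it returns either an induced tree containing three terminals or an extended strip decomposition, which shows that no such tree exists. The algorithm uses no dynamic graph data structure. It grows an induced line graph along one fixed search tree, computes the triconnected components of the root graph, and then classifies the remaining vertices all at once. Its analysis is also a new proof of the characterization of Chudnovsky and Seymour.
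\end{abstract}

\section{Introduction}

Let $G$ be a simple undirected graph with $n$ vertices and $m$ edges. An \emph{induced tree} of $G$ is a tree that is an induced subgraph of $G$. An instance of the \emph{three-in-a-tree} problem consists of $G$ and three of its vertices, called terminals, and the question is whether some induced tree contains all three. Chudnovsky and Seymour~\cite{CS} showed that the problem is solvable in $O(mn^2)$ time. The best bound known to us is $O(m\log^2 n)$, due to Lai, Lu, and Thorup~\cite[Theorem~1.1]{LLT}. They asked for a further reduction and named two separate obstacles to it~\cite[\S7]{LLT}: the cost of dynamic connectivity and the cost of repeatedly recoloring vertices. We avoid both and obtain linear time.

\begin{thm}\label{thm:main}
The three-in-a-tree problem on a simple graph with $n$ vertices and $m$ edges can be solved deterministically in $O(m+n)$ time. If the answer is positive, then an induced tree containing the terminals is found within the same time.
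\end{thm}

\subsection{Significance of the certificates}

Three-in-a-tree is used in two ways. Algorithms for detecting induced subgraphs call it as a subroutine on many auxiliary graphs~\cite{CL,CS,LLT}. Work on independent sets in graphs without long claws~\cite{CPPT,GLMPPR} and on the tree independence number~\cite{CCLMS} uses instead the \emph{extended strip decomposition} (see \S\ref{sec:esd}) that exists when the answer is negative. The second use calls for a version with a terminal set $Z$ of any size, where one asks for an induced tree containing some three members of $Z$. Chudnovsky and Seymour solve this version in polynomial time, whereas the bound of~\cite{LLT} is stated for three terminals. Theorem~\ref{thm:main} is a special case of the following result.

\begin{thm}\label{thm:cert}
Given a connected simple graph $G$ with $m$ edges and a set $Z$ of at least three vertices, one can compute deterministically in $O(m)$ time either an induced tree containing at least three vertices of $Z$ or an extended strip decomposition of $(G,Z)$. The two outcomes exclude each other, and the constant in the time bound does not depend on $|Z|$.
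\end{thm}

\begin{figure}[t]
\centering
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{|r||c|c|}
\hline
 & earlier bound & this paper\\
\hline\hline
three-in-a-tree & $O(m\log^2 n)$~\cite{LLT} & $O(m)$: Theorem~\ref{thm:main}\\
\hline
tree or decomposition, any $Z$ & polynomial~\cite{CS} & $O(m)$: Theorem~\ref{thm:cert}\\
\hline
theta & $O(mn^4\log^2 n)$~\cite{LLT} & $O(mn^4)$: Theorem~\ref{thm:app}\\
\hline
pyramid & $O(mn^3\log^2 n)$~\cite{LLT} & $O(mn^3)$: Theorem~\ref{thm:app}\\
\hline
beetle & $O(m^2n^2\log^2 n)$~\cite{LLT} & $O(m^2n^2)$: Theorem~\ref{thm:app}\\
\hline
\end{tabular}
\caption{Running times on a connected graph with $n$ vertices and $m$ edges.}
\label{fig:table}
\end{figure}

\subsection{Implications}

Thetas, pyramids, and beetles are induced subgraphs that arise in the detection of even and odd holes; see~\cite{LLT} for their definitions. Lai, Lu, and Thorup~\cite[Lemmas~6.1--6.3]{LLT} reduce their detection to $O(mn^2)$, $O(mn)$, and $O(m^2)$ instances of three-in-a-tree, respectively. Each instance has at most $n$ vertices and is built in $O(n^2)$ time. Theorem~\ref{thm:main} therefore gives the last three rows of Figure~\ref{fig:table}.

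\begin{thm}\label{thm:app}
In a graph with $n$ vertices and $m$ edges, thetas can be detected in $O(mn^4)$ time, pyramids in $O(mn^3)$ time, and beetles in $O(m^2n^2)$ time.
\end{thm}

\subsection{Other related work}

Several neighboring problems are NP-complete. These include deciding whether two given vertices lie on an induced cycle or three lie on an induced path~\cite{Bienstock}, and deciding whether $k$ given vertices lie in an induced tree when $k$ is part of the input~\cite{DP}. The last problem is solved in polynomial time for $k=4$ in triangle-free graphs~\cite{DPT} and for every $k$ in graphs of girth at least $k$~\cite{LT}. For algorithms on holes and perfect graphs that came after~\cite{LLT}, see Chiu, Lai, and Lu~\cite{CLL}.

\subsection{Techniques}

Both earlier algorithms maintain a partial decomposition and repeatedly look for a connected set that violates it. We maintain only an induced subgraph of $G$ that is a line graph. Its root graph, the \emph{skeleton}, grows by ears. When a vertex can no longer be added to the line graph, we discard it, together with everything that it reaches through vertices with no neighbor in the line graph. This rule keeps one search tree of $G$ valid throughout, so each ear is found by following parent pointers. The rule may destroy some ears. We prove that a destroyed ear either is hidden behind a 2-cut of the final skeleton or leads to the desired tree. Hence one triconnected component of the final skeleton determines the shape of the decomposition. The rest of $G$ is then placed by counting neighbors and computing connected components.

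We build on several known ideas. The approach through line graphs and strips, including the exchange of one rung of a strip for another, is due to Chudnovsky and Seymour~\cite{CS}. The use of a triconnected component as a coarse view of a finer structure is due to Lai, Lu, and Thorup~\cite{LLT}. Our core corresponds to their aiding net, and we adapt their terms sapling, chunk, tame, and wild. Our Lemma~\ref{lem:wild} is a constructive counterpart, for line graphs, of their Lemma~3.2, and we give a separate proof of it. The search tree is a form of the path argument of Gy\'arf\'as~\cite{Gyarfas}; see~\cite{POS} for a related tree. Reading ears off a search tree is in the spirit of chain decompositions~\cite{Schmidt}. Our proof of Theorem~\ref{thm:cert} relies only on Menger's theorem, in its matroid form, and on the linear-time computation of triconnected components.

\subsection{Road map}

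Section~\ref{sec:background} gives the background. Section~\ref{sec:skeleton} defines skeletons, states two major lemmas, and derives Theorems~\ref{thm:main} and~\ref{thm:cert} from them. Section~\ref{sec:decompose} proves the lemma that turns a skeleton into a decomposition. Section~\ref{sec:grow} proves the lemma that constructs the skeleton. Section~\ref{sec:conclusion} has concluding remarks.

\section{Background}\label{sec:background}

\subsection{Preliminaries}

Graphs are given by adjacency lists on a RAM with $O(\log n)$-bit words. We write $N(y)$ for the set of neighbors of a vertex $y$ in $G$, and $N(Y)$ for the set of vertices outside $Y$ with a neighbor in $Y$. Paths are \emph{disjoint} if they share no vertex. An edge of a simple graph is identified with the set of its two ends.

Consider a multigraph with a distinguished vertex set $L$. A vertex set $U$ is \emph{independent} if there are $|U|$ disjoint paths from $U$ to $L$, where a path may be a single vertex. The independent sets form a matroid~\cite{Perfect}, and the words \emph{rank} and \emph{span} refer to it. By Menger's theorem, the rank of $U$ is the least size of a vertex set meeting all paths from $U$ to $L$. With $O(1)$ searches for augmenting paths, an independent subset of $U$ of bounded size can be enlarged within $U$, or shown to be maximal, in linear time.

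We use triconnected components in the following form, where $F^\dagger$ is the triconnected component containing $V(F_0)$.

\begin{lem}[Hopcroft and Tarjan~\cite{HT}; Gutwenger and Mutzel~\cite{GM}]\label{lem:spqr}
Let $F$ be a $2$-connected loopless multigraph with a $3$-connected simple subgraph $F_0$. In linear time one can compute a $3$-connected simple graph $F^\dagger$ with $V(F_0)\subseteq V(F^\dagger)\subseteq V(F)$ and a subgraph $F_e$ of $F$ for each edge $e=uv$ of $F^\dagger$, with the following properties. The graphs $F_e$ partition the edges of $F$. Each $F_e$ is a nonempty union of $uv$-paths and meets $V(F^\dagger)$ only in $u$ and $v$. Each vertex outside $F^\dagger$ is in exactly one $F_e$.
\end{lem}

\subsection{Chudnovsky and Seymour's characterization}\label{sec:esd}

We follow the formulation in~\cite{CPPT}. An \emph{extended strip decomposition} of $(G,Z)$ consists of a simple graph $M$ and a partition of $V(G)$ into possibly empty sets $\eta(e)$, $\eta(u)$, and $\eta(\Delta)$, indexed by the edges $e$, vertices $u$, and triangles $\Delta$ of $M$. In addition, each \emph{strip} $\eta(e)$ has a subset $\eta(e,u)$ for each end $u$ of $e$. The following \emph{Conditions~E} are required.
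\begin{enumerate}[label=\emph{E\arabic*:},leftmargin=*]
\item If distinct edges $e$ and $f$ of $M$ share an end $u$, then every vertex of $\eta(e,u)$ is adjacent to every vertex of $\eta(f,u)$.
\item Every other edge of $G$ between distinct parts joins $\eta(u)$ to some $\eta(e,u)$, or joins $\eta(\Delta)$ to $\eta(uv,u)\cap\eta(uv,v)$ for an edge $uv$ of $\Delta$.
\item For each $z\in Z$, some degree-one vertex $\ell$ of $M$ and its edge $e$ satisfy $\eta(e,\ell)=\{z\}$.
\end{enumerate}
Chudnovsky and Seymour~\cite{CS} proved that a connected graph has such a decomposition if no induced tree contains three vertices of $Z$. We do not use this theorem; it follows from Theorem~\ref{thm:cert}. We do need the easy converse.

\begin{lem}[Chudnovsky and Seymour~\cite{CS}]\label{lem:easy}
If $(G,Z)$ has an extended strip decomposition, then no induced tree of $G$ contains three vertices of $Z$.
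\end{lem}

\begin{proof}
Suppose that $T$ is such a tree. Let $\Gamma$ be the graph on the $k$ strips that meet $T$, two being adjacent if an edge of $T$ joins them. Each component $C$ of the part of $T$ outside the strips lies in one set $\eta(u)$ or $\eta(\Delta)$. Two neighbors of $C$ in distinct strips are adjacent, so they cannot both be in $T$. Hence $\Gamma$ is connected. As $T$ has no triangle, it meets at most two of the sets $\eta(e,u)$ for each $u$. So a strip has at most one neighbor in $\Gamma$ for each of its ends, and none for an end of degree one. By Condition~E3 the degrees in $\Gamma$ sum to at most $2k-3$, contradicting connectivity.
\end{proof}

\section{Skeletons and their cores}\label{sec:skeleton}

Let $G$ be connected and $|Z|\ge3$. Attach to each terminal $z\in Z$ a new vertex of degree one, its \emph{tip}. From now on $G$ includes the tips, except that a decomposition of $(G,Z)$ refers to the original graph. A \emph{sapling} is an induced tree containing at least three tips. Deleting the tips from a sapling gives an induced tree with at least three terminals.

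To \emph{find} an object means to compute it in $O(m)$ time from the objects in the hypothesis. Each of our procedures calls the earlier ones a bounded number of times. We discuss running time only where more is needed than a bounded number of scans and graph searches.

Fix a set $L$ of \emph{leaves}, one for each tip. A \emph{model} is a loopless multigraph $H$ whose edge set $E(H)$ is a subset of $V(G)$. We call its vertices \emph{nodes} and its edges \emph{links}, and we require the following \emph{Conditions~M}.
\begin{enumerate}[label=\emph{M\arabic*:},leftmargin=*]
\item Two links share a node if and only if they are adjacent in $G$.
\item A link is incident with a leaf $\ell\in L$ if and only if it is the tip for $\ell$.
\end{enumerate}
Thus $G[E(H)]$ is the line graph of $H$. The links of a path of $H$ form an induced path of $G$, and there is no edge of $G$ between two disjoint paths of $H$. For a node or set of nodes $\tau$, let $\delta_H(\tau)$, or just $\delta(\tau)$, be the set of links with an end in $\tau$. For a vertex or vertex set $Y$ of $G$, let $N(Y,H)=N(Y)\cap E(H)$. Ranks are always taken with respect to $L$.

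A \emph{route} is a path between two distinct leaves. A \emph{skeleton} is a connected model that contains all leaves and is a union of routes. In a skeleton, each nonleaf node has at least two distinct neighbors, and every two nodes are independent. All terminals are links, so no vertex outside $E(H)$ is adjacent to a tip.

An \emph{ear} of a model $H$ is a path $Y$ between two distinct nodes of $H$, whose links and other nodes are new, such that $H+Y$ is a model. A \emph{tripod} is defined in the same way, with three paths that join one new node to three distinct nodes of $H$ and are otherwise disjoint. In both cases the nodes shared with $H$ are the \emph{feet} of $Y$. New nodes are not leaves, and their names are immaterial. Adding an ear or a tripod to a skeleton gives a skeleton, since every two feet are independent.

For a multigraph $F$ containing $L$, let $F^+$ be obtained by adding three nodes adjacent to one another and to all leaves. A \emph{core} of a skeleton $H$ is a simple graph $H^\dagger$, whose vertices are \emph{hubs} and whose edges are \emph{arcs}, together with a subgraph $H_e$ of $H$ for each arc $e$, its \emph{chunk}. It must satisfy the following \emph{Conditions~C}.
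\begin{enumerate}[label=\emph{C\arabic*:},leftmargin=*]
\item $L\subseteq V(H^\dagger)\subseteq V(H)$, and $(H^\dagger)^+$ is $3$-connected.
\item The chunks partition the links. The hubs in $H_e$ are the ends of $e$. The other nodes of $H_e$, its \emph{inner} nodes, are in no other chunk.
\item $H_e$ is a nonempty union of paths between the ends of $e$.
\end{enumerate}
Two chunks share at most one node, so a link with both ends in $H_e$ belongs to $H_e$. For a nonleaf end $u$ of $e$, put
\[
D(e,u)=\delta(u)\setminus E(H_e).
\]
Since $u$ is on at least three arcs, $D(e,u)$ meets at least two chunks. Its links therefore lead from $u$ to at least two distinct nodes, none of them in $H_e$. A set of nodes is \emph{confined} if one chunk contains it. A confined set has rank at most two.

\begin{lem}\label{lem:core}
Let $H$ be a skeleton.
\begin{enumerate}[label=(\arabic*)]
\item We can find a core of $H$.
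\item Let $U$ be a set of nodes of rank at most two. If $|U|\ge3$ or $U$ contains both ends of a link, then $U$ is confined.
\end{enumerate}
\end{lem}

\begin{proof}
Statement~1: The graph $H^+$ is $2$-connected, and $L$ and the three added nodes induce a $3$-connected subgraph. Apply Lemma~\ref{lem:spqr}. Every edge at an added node has both ends in $F^\dagger$ and has no parallel edge, so it is a graph $F_e$ by itself. Deleting the added nodes from $F^\dagger$ leaves a core.

Statement~2: We may assume $|U|\ge3$. Let $W$ be a set of at most two nodes meeting all paths from $U$ to $L$. Each member of $W$ is a hub or an inner node of one chunk, and $(H^\dagger)^+$ stays connected when any two of its vertices and edges are deleted. So every hub outside $W$ reaches $L$ in $H-W$. Hence each $p\in U\setminus W$ is an inner node of a chunk, and by Condition~C3 this chunk contains two nodes of $W$. At most one chunk does so, and it contains $U$.
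\end{proof}

Each skeleton below comes with a fixed core. An ear or tripod of $H$ is \emph{crossing} if its set of feet is not confined. A \emph{breach} of $H$ is a sapling of $G$, a crossing ear of $H$, or a crossing tripod of $H$.

\subsection{Two major lemmas and the algorithm}

\begin{lem}\label{lem:decompose}
Given a skeleton $H$, we can find an extended strip decomposition of $(G,Z)$ or a breach of $H$.
\end{lem}

\begin{lem}\label{lem:grow}
We can find a sapling, or else a skeleton $H$ and a record of its construction with the following property: given the record and any breach of $H$, we can find a sapling.
\end{lem}

\noindent\fbox{\emph{Algorithm A}}
\begin{enumerate}[label=\emph{Step A\arabic*:},leftmargin=*]
\item Apply Lemma~\ref{lem:grow}. If it gives a sapling, then return it.
\item Find a core of the resulting skeleton $H$ and apply Lemma~\ref{lem:decompose}. If it gives a decomposition, then return it.
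\item Turn the breach into a sapling by Lemma~\ref{lem:grow} and return it.
\end{enumerate}

\subsection{Reducing Theorems~\ref{thm:main} and~\ref{thm:cert} to Lemmas~\ref{lem:decompose} and~\ref{lem:grow}}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:cert}]
Each step of Algorithm~A runs at most once and takes $O(m)$ time. Together with Lemma~\ref{lem:easy}, this proves Theorem~\ref{thm:cert}. For Theorem~\ref{thm:main}, answer negatively if the three terminals are not in one component. Otherwise apply Theorem~\ref{thm:cert} to that component.
\end{proof}

\section{Proving Lemma~\ref{lem:decompose}}\label{sec:decompose}

Section~\ref{sec:wild} describes how a connected set can attach to a skeleton. Section~\ref{sec:swap} shows that conclusions drawn after replacing a chunk can be carried back to the original skeleton. Section~\ref{sec:label} builds the decomposition.

\subsection{Attachments to a skeleton}\label{sec:wild}

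\begin{lem}\label{lem:basic}
Let $P$ be an induced path of $G$ between two tips. Let $Q$ be an induced path, disjoint from $P$, from a third tip to a vertex $y$, and suppose that $y$ is the only vertex of $Q$ with a neighbor in $P$. Unless the neighbors of $y$ in $P$ are exactly two consecutive vertices, we can find a sapling.
\end{lem}

\begin{proof}
Take $P\cup Q$ and delete the vertices of $P$ strictly between the first and last neighbors of $y$.
\end{proof}

For a set $S$ of links, an \emph{$S$-leg} is a path that ends at a leaf and whose first link is its only link in $S$.

\begin{lem}\label{lem:probe}
Let $K$ be a model that is a union of routes. Let $Q$ be an induced path of $G-E(K)$ from a tip to a vertex $y$, and suppose that $y$ is the only vertex of $Q$ with a neighbor in $E(K)$. We can find a sapling or a nonleaf node $p$ with $N(y,K)=\delta_K(p)$.
\end{lem}

\begin{proof}
Let $S=N(y,K)$ and take a route $P$ with a link in $S$. By Lemma~\ref{lem:basic} we may assume that $S\cap E(P)$ consists of the two links of $P$ at a node $p$. Suppose $S\ne\delta(p)$. Let $T$ be the set of ends, other than $p$, of the links in the symmetric difference $S\mathbin{\triangle}\delta(p)$. Every node of $K-p$ reaches a leaf in $K-p$, so there is a shortest path in $K-p$ from $T$ to $L\cup V(P)$. It has no link in $S$, as such a link has both ends in $T$. If it ends on $P$, extend it along $P-p$ to a leaf. The resulting path $A$ joins some $t\in T$ to a leaf and has no link in $S$. It is disjoint from one of the two subpaths of $P$ from $p$ to a leaf, say $B$, which is an $S$-leg.

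Let $x=tt'$ be in $S\mathbin{\triangle}\delta(p)$, so $x\in S$ if and only if $t'\ne p$. If $t'$ is on $B$, then $A+x+B$ contains a route with exactly one link in $S$. Otherwise $A+x$ contains an $S$-leg disjoint from $B$. The route, or the two legs, form a sapling with $Q$.
\end{proof}

For the rest of this section, $H$ is a skeleton. A \emph{position} is a pair $(e,\tau)$, where $e$ is an arc and $\tau\subseteq e$. The position of a link of $H_e$ consists of $e$ and the set of hubs incident with the link. Positions $(e,\tau)$ and $(f,\sigma)$ \emph{conflict} if $e\ne f$ and $\tau\cap\sigma=\varnothing$. So two links conflict exactly when they are in different chunks and are nonadjacent in $G$. A set of positions or links is \emph{tame} if no two members conflict, and \emph{wild} otherwise.

\begin{lem}\label{lem:tame}
A set of positions is tame if and only if (a) all have the same arc, or (b) all their sets $\tau$ share a hub, or (c) for some triangle of $H^\dagger$, each is $(e,e)$ for an arc $e$ of that triangle. The shortest wild prefix of a sequence of positions, with a conflicting pair in it, can be computed in linear time.
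\end{lem}

\begin{proof}
Each of (a)--(c) implies tameness. Consider a tame set with at least two arcs. No $\tau$ is empty. If it contains $(e,\{u\})$, then all positions with other arcs contain $u$. As those arcs meet $e$ only in $u$, all positions with arc $e$ contain $u$ too, giving (b). Otherwise all positions have the form $(e,e)$, and pairwise intersecting edges of a simple graph form a star or a triangle. While scanning a sequence, each of (a)--(c) can be monitored in constant time per element. When all three fail, the last element conflicts with an earlier one.
\end{proof}

In particular, a tame set of links that meets two chunks is a clique of $G$.

Let $S$ be a set of links. An \emph{$S$-fork} is a route with exactly one link in $S$ together with an $S$-leg disjoint from it. An \emph{$S$-claw} consists of three disjoint $S$-legs. We say that $S$ \emph{fits} an arc $e$ if $S\setminus E(H_e)=\delta(\tau)\setminus E(H_e)$ for some $\tau\subseteq e\setminus L$.

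\begin{lem}\label{lem:sets}
Given a wild set $S$ of links that contains no tip, we can find an $S$-fork, an $S$-claw, an arc that $S$ fits, or two nodes $p,q$ such that $S=\delta(\{p,q\})$ and $\{p,q\}$ is not confined.
\end{lem}

\begin{proof}
The four ends of two conflicting links of $S$ are not confined. By Lemma~\ref{lem:core}(2) there are three disjoint paths from these ends to $L$, each containing only one of the four. Two of them start at the ends of the same link. This gives a route $P$ with a link in $S$ and an $S$-leg $Q$ disjoint from $P$. If the first and last links of $S$ on $P$ are equal, we have a fork. If they are disjoint, we have a claw. So assume that $S\cap E(P)=\{pa,pb\}$, and let $Q$ start at $q$ with the link $qc$. Neither $p$ nor $q$ is a leaf.

Call the links of $S\mathbin{\triangle}\delta(\{p,q\})$ \emph{defects}. Let $H'$ be obtained from $H$ by deleting $p$, $q$, and all links of $S$. Let $T$ be the set of nodes of $H'$ that are ends of defects, and let $W$ be the set of nodes of $H'$ joined to $q$ by a link of $S$. Then $c\in W$, and $\{a,b,c\}$ is independent in $H'$.

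\emph{Case 1: in $H'$, either $T$ has rank zero or $T\cup W$ has rank one.} We show that $U=T\cup\{p,q\}$ has rank at most two in $H$. Every link of $S$ not incident with $p$ or $q$ has both ends in $T$. So if a path from $T$ to $L$ avoids $p$ and $q$, then its part from its last node in $T$ onward lies in $H'$. Hence $\{p,q\}$ meets all paths from $U$ to $L$ when $T$ has rank zero. Otherwise, let $s$ meet all paths of $H'$ from $T\cup W$ to $L$. All neighbors of $q$ other than $p$ are in $T\cup W$. So a path from $U$ to $L$ avoiding $p$ meets $T\cup W$, and from its last node in that set onward it lies in $H'$. Hence $\{p,s\}$ meets all paths from $U$ to $L$.

If there is a defect, then $U$ is confined by Lemma~\ref{lem:core}(2). If $U$ lies in a chunk $H_e$, then all defects belong to $H_e$, and $S$ fits $e$. In the remaining situation there is no defect and $U=\{p,q\}$ is not confined, which is the last outcome.

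\emph{Case 2: otherwise.} There are distinct $t\in T$ and $c'\in W$ such that $\{t,c'\}$ is independent and spans $c$ in $H'$. Indeed, if some $t\in T$ is not spanned by $c$, take $c'=c$. If not, take a node $t\in T$ of rank one, which spans $c$, and a node $c'\in W$ not spanned by $c$. One of $a$ and $b$, say $b$, is not spanned by $\{t,c'\}$. Take disjoint paths of $H'$ from $t$, $b$, and $c'$ to $L$. Let $A$ be the first. Extend the other two to disjoint $S$-legs $B$ and $C$ starting at $p$ and $q$.

Let $x=tt'$ be a defect, so $x\in S$ if and only if $t'\notin\{p,q\}$. If $t'$ is on $B$, then $A+x+B$ contains a route with exactly one link in $S$, which forms a fork with $C$. The case that $t'$ is on $C$ is symmetric. Otherwise $A+x$ contains an $S$-leg, which forms a claw with $B$ and $C$.
\end{proof}

\begin{lem}\label{lem:lift}
Let $Y=y_1\cdots y_k$ be an induced path of $G-E(H)$, and let $S=N(Y,H)$. Given an $S$-fork or an $S$-claw, we can find a sapling, unless there are an index $j$ and pairwise disjoint links $x,x',x''$, not all in one chunk, such that
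\[
x\in N(\{y_1,\dots,y_j\}),\qquad x'\in N(\{y_{j+1},\dots,y_k\}),\qquad x''\in N(y_j)\cap N(y_{j+1}).
\]
\end{lem}

\begin{proof}
A fork becomes a sapling when its two links in $S$ are joined by a shortest path through $Y$. The first links of a claw are pairwise disjoint. They are not all in one chunk, since their ends have rank at least three. Take a minimal subpath $Y'$ of $Y$ containing a neighbor of each of them. If $Y'$ is one vertex, it forms a sapling with the claw. Otherwise, the first vertex of $Y'$ is the only neighbor in $Y'$ of one of the three links, $x$, and the last vertex is the only neighbor of another, $x'$. Their two legs and $Y'$ form an induced path between two tips. Apply Lemma~\ref{lem:basic} to this path and the third leg, whose first link is $x''$.
\end{proof}

For an arc $e$, let $H-e$ be the model obtained by deleting the links and inner nodes of $H_e$. An \emph{$e$-rung} of $H$ is an ear of $H-e$ whose feet are the ends of $e$. Its first and last links, which may coincide, are its \emph{ports}. By Condition~C3, each link of $H_e$ is on an $e$-rung. If $y$ is a link of any $e$-rung, then $N(y,H)$ fits $e$.

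\begin{lem}\label{lem:wild}
Let $Y$ be a connected vertex set of $G-E(H)$ with $N(Y,H)$ wild. We can find a sapling, a crossing ear with all links in $Y$, or an arc $e$ and an $e$-rung that has a port in $Y$ and all links in $Y\cup E(H_e)$.
\end{lem}

\begin{proof}
Replace $Y$ by a shortest path in $G[Y]$ between the neighborhoods of two conflicting links. Pass to the shortest prefix with a wild set of neighbors, and then to its shortest suffix with this property. Now $Y=y_1\cdots y_k$ is an induced path, $S=N(Y,H)$ is wild, and $N(Y',H)$ is tame for every proper subpath $Y'$. Consequently:
\begin{itemize}
\item[$(*)$] Of any two conflicting links in $S$, one has $y_1$ as its only neighbor in $Y$ and the other has $y_k$ as its only neighbor in $Y$.
\end{itemize}
Apply Lemma~\ref{lem:sets}. A fork or claw gives a sapling by Lemma~\ref{lem:lift}: in the exceptional case, $x''$ would conflict with $x$ or $x'$, contrary to $(*)$.

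For the other outcomes we use an elementary fact. Let $A$ and $B$ be sets with $|A|,|B|\ge2$ and $|A\cup B|\ge3$. Then the bipartite graph on disjoint copies of $A$ and $B$, with $s\in A$ joined to $t\in B$ whenever $s\ne t$, is connected.

\emph{Case 1: $S=\delta(\{p,q\})$ and $\{p,q\}$ is not confined.} No chunk meets both $\delta(p)$ and $\delta(q)$, so links $ps$ and $qt$ conflict whenever $s\ne t$. Each of $p$ and $q$ has at least two neighbors. Together they have at least three, since otherwise $p$, $q$, and their neighbors would be confined by Lemma~\ref{lem:core}(2). So the conflicts between $\delta(p)$ and $\delta(q)$ form a connected bipartite graph. By $(*)$, up to reversing $Y$, the links at $p$ are adjacent in $Y$ only to $y_1$ and those at $q$ only to $y_k$. Thus $Y$ is a crossing ear.

\emph{Case 2: $S\setminus E(H_e)=D(e,u)\cup D(e,v)$ for an arc $e=uv$ with nonleaf ends.} The links of these two sets lead to at least three nodes outside $H_e$. Otherwise two such nodes would separate $u$ and $v$ from $L$, and Lemma~\ref{lem:core}(2) would put all four in one chunk. As in Case~1, we may assume that $D(e,u)$ is adjacent in $Y$ only to $y_1$ and $D(e,v)$ only to $y_k$. Thus $Y$ is an $e$-rung.

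\emph{Case 3: $S\setminus E(H_e)=D(e,u)$ for a nonleaf end $u$ of $e=uv$.} As $S$ is wild, it has a link $x$ of $H_e$ not incident with $u$. This link conflicts with all of $D(e,u)$, so we may assume that $D(e,u)$ is adjacent in $Y$ only to $y_1$. By Condition~C3, some path $P$ of $H_e-u$ starts with $x$ and ends at $v$. A shortest path in $G[Y\cup E(P)]$ from $y_1$ to the last link of $P$ is an $e$-rung.

A wild set is not contained in a chunk, so these cases are exhaustive.
\end{proof}

\subsection{Replacing a chunk by a rung}\label{sec:swap}

\begin{lem}\label{lem:transfer}
Let $e$ be an arc. Suppose that either
\begin{enumerate}[label=(\alph*)]
\item $J=H$, and $Y$ is an ear of $J-e$ with a foot that is not an end of $e$; or
\item $J=H-f$ for an arc $f\ne e$, and $Y$ is an ear of $J-e$ whose feet are the ends of $f$.
\end{enumerate}
Then $Y$ is an ear of $J$, or we can find a breach of $H$.
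\end{lem}

\begin{proof}
Let $e=uv$, and let $w\notin e$ and $t$ be the feet of $Y$. Since $\{u,v,w\}$ is not confined, $H$ has disjoint paths $P_u,P_v,P_w$ from $u,v,w$ to $L$. If $t$ is on $P_w$, exchange the names of $w$ and $t$ and shorten $P_w$. So $t$ is not on $P_w$. None of the three paths contains both ends of $e$ or, in case~(b), both ends of $f$. Hence they lie in $J-e$.

The model $K=H_e\cup P_u\cup P_v$ is a union of routes. The links of $P_w+Y$ form an induced path $Q$ of $G$ that starts at a tip outside $E(K)$, and no link of $P_w$ has a neighbor in $E(K)$. If $t\in e$, then the last link of $Y$ is adjacent to the first link of $P_t$ or, when $t$ is a leaf, is a tip in $E(K)$. Hence, if no vertex of $Q$ has a neighbor in $E(K)$, then $t\notin e$ and $Y$ is an ear of $J$.

Otherwise let $y$ be the first vertex of $Q$ with a neighbor in $E(K)$. It is a link of $Y$, and neither it nor an earlier vertex of $Q$ is in $E(K)$. By Lemma~\ref{lem:probe} we may assume that $N(y,K)=\delta_K(p)$ for a nonleaf node $p$. In particular, $y$ is not a tip.

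\emph{Case 1: $p$ is on $P_u\cup P_v$.} Then $y$ is adjacent to a link of $P_u\cup P_v$. So $y$ is the last link of $Y$, the node $t$ is a nonleaf node of $P_u\cup P_v$, and $t$ and $p$ are incident with the same links of these paths. Hence $t=p$. It follows that $N(y,H_e)=\delta_{H_e}(t)$, so $Y$ is an ear of $J$.

\emph{Case 2: $p$ is an inner node of $H_e$.} Let $\tau$ be the set of feet of $Y$ incident with $y$. As $y$ has no neighbor on $P_u\cup P_v$, we have $\tau\cap e=\varnothing$ and $N(y,J)=\delta_J(\tau\cup\{p\})$.

Suppose first that $\tau=\{w,t\}$. Then $S=N(y,H)$ contains $\delta(p)$ and the first link of $P_w$. That link has no end in $H_e$, so $S$ is wild and does not fit $e$. Nor does $S$ fit another arc, because its links in $H_e$ would then all be incident with one hub, whereas $p$ has two distinct neighbors. So $y$ is on no rung of $H$, and in particular $y\notin E(H)$. Lemma~\ref{lem:wild} applied to $\{y\}$ gives a breach.

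Otherwise we obtain an ear $Y'$ of $J$ between $p$ and a node outside $H_e$. If $t\notin\tau$, it consists of the links of $Y$ from $w$ up to and including $y$. If $\tau=\{t\}$, it consists of $y$ alone. In case~(a), $Y'$ is a crossing ear of $H$, and this completes the proof of~(a). In case~(b), apply~(a) to the arc $f$ and the ear $Y'$ of $H-f$. Either we get a breach, or $Y'$ is an ear of $H$, and then it is crossing.
\end{proof}

For an $e$-rung $R$, let $H^R=(H-e)+R$. This is a skeleton with the same core $H^\dagger$, in which the chunk of $e$ is $R$.

\begin{lem}\label{lem:swap}
Let $R$ be an $e$-rung of $H$.
\begin{enumerate}[label=(\arabic*)]
\item Given a breach of $H^R$, we can find a breach of $H$.
\item Given an $f$-rung of one of $H$ and $H^R$, either it is an $f$-rung of both, or we can find a breach of $H$.
\end{enumerate}
\end{lem}

\begin{proof}
Statement~1: Let $Y$ be a crossing ear or tripod of $H^R$. If a foot of $Y$ is an inner node of $R$, then another foot $w$ is outside $R$. In that case, replace $Y$ by the union of $R$ and the path of $Y$ between these two feet. This is a tripod of $H-e$ whose feet are $w$ and the ends of $e$. So in all cases we have an ear or tripod $Y$ of $H-e$ whose feet are not confined in $H$. It has a foot $w\notin e$ and is the union of at most two ears of $H-e$ starting at $w$. Apply Lemma~\ref{lem:transfer}(a) to each. If they are ears of $H$, then $Y$ is a crossing ear or tripod of $H$.

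Statement~2: If $f=e$, there is nothing to prove. Otherwise the rung is an ear of $(H-f)-e=(H^R-f)-e$. Apply Lemma~\ref{lem:transfer}(b) to the other skeleton, and then Statement~1 if needed.
\end{proof}

The position of a link on a rung $R$ means its position in $H^R$.

\begin{lem}\label{lem:bridge}
Let $x$ and $x'$ be links with conflicting positions on rungs $R$ and $R'$ of $H$, and let $Q$ be an $xx'$-path of $G$. We can find a breach of $H$ or a rung of $H$ with a port in the interior of $Q$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:swap}(2) we may assume that $R'$ is a rung of $H^R$. Let $H'=(H^R)^{R'}$. By two applications of Lemma~\ref{lem:swap}, it suffices to find the breach or rung for $H'$. If an interior vertex of $Q$ is a link of $H'$ incident with a hub, then it is a port of a rung of $H'$. Otherwise list the vertices of $Q$ that are links of $H'$, in order. Some two consecutive members of the list conflict. This is clear if the list is $x,x'$. If it is longer, take two consecutive members in different chunks; one of them is incident with no hub. The two conflicting links are nonadjacent, so the part of $Q$ strictly between them is nonempty. Apply Lemma~\ref{lem:wild} to this part.
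\end{proof}

\subsection{Labeling the ports}\label{sec:label}

A vertex $y$ of $G$ \emph{admits} a position $(e,\tau)$ if $y\notin E(H-e)$, $N(y,H-e)=\delta_{H-e}(\tau)$, and each leaf is in $\tau$ exactly when $y$ is its tip. For given $y$ and $e$ there is at most one such $\tau$, and a link of $H$ admits only its own position. The $e$-rungs, for $e=uv$, are the single vertices admitting $(e,e)$ and the induced paths whose ends admit $(e,\{u\})$ and $(e,\{v\})$ and whose other vertices admit $(e,\varnothing)$.

A vertex is \emph{narrow} if it admits some $(e,\varnothing)$, and \emph{wide} otherwise. A vertex admitting $(e,\tau)$ with $\tau\ne\varnothing$ is a tip or has neighbors in two chunks, so it is wide. In particular, all ports are wide.

We give vertices \emph{labels}, which are positions, by the following \emph{Rules~R}. Here $e=uv$ ranges over all arcs.
\begin{enumerate}[label=\emph{R\arabic*:},leftmargin=*]
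\item A link of $H$ incident with a hub is labeled with its position. A vertex admitting $(e,e)$ is labeled with $(e,e)$.
\item Two adjacent vertices admitting $(e,\{u\})$ and $(e,\{v\})$ are labeled with these positions.
\item Let $K$ be a component of the subgraph induced by the narrow vertices. Suppose that every vertex of $K\cup N(K)$ admits a position with arc $e$, and that both $(e,\{u\})$ and $(e,\{v\})$ occur. Then each vertex of $N(K)$ is labeled with its position with arc $e$.
\end{enumerate}

\begin{lem}\label{lem:label}
\leavevmode
\begin{enumerate}[label=(\arabic*)]
\item We can find all labels.
\item Given a vertex $y$ and one of its labels, we can find a rung on which $y$ is a port with that position.
\item Given a rung with an unlabeled port, we can find a breach of $H$.
\end{enumerate}
\end{lem}

\begin{proof}
Statement~1: The positions admitted by links and narrow vertices are immediate from their neighborhoods. Let $y\notin E(H)$ be wide and let $S=N(y,H)$. We claim that $y$ admits at most one position, unless $S=\delta(u)$ for a hub $u$, in which case it admits exactly the positions $(e,\{u\})$ with $u\in e$.

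Suppose that $y$ admits $(e,\tau)$ and $(f,\sigma)$ with $e\ne f$. The sets $\tau$ and $\sigma$ are nonempty and contain no leaf. Suppose that $u\in\tau\setminus\sigma$. We have $D(e,u)\subseteq S\subseteq E(H_f)\cup\delta(\sigma)$. If $u\in f$, a link at $u$ in a third chunk violates this. So $u\notin f$, and the links of $D(e,u)$ lead exactly to the two ends of $f$. Hence $\sigma=f$ and $e\cap f=\varnothing$. The same argument now applies to both ends of $f$, giving $\tau=e$, and then to the other end of $e$. Thus no link leaves $H_e\cup H_f$, which has no leaf, a contradiction. By symmetry $\tau=\sigma$, so both equal $\{u\}$ for the common end $u$ of $e$ and $f$. Then $S=D(e,u)\cup D(f,u)=\delta(u)$, proving the claim.

To compute the positions admitted by $y$, pick two links of $S$ in different chunks. If $y$ admits $(e,\tau)$, then $\tau$ contains one of their ends $u$, and $u$ is on at most $|S|+1$ arcs. This leaves $O(|S|)$ candidates. One scan of $S$ counts its links in each chunk, at each hub, and at each end of each chunk. Comparing with the corresponding totals for $H$ tests a candidate in constant time. So after $O(m)$ total time we can decide in constant time whether a given vertex admits a given position, and we know the unique set $\tau$, if any, of each wide vertex.

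For each edge in Rule~R2 and each component in Rule~R3, these sets leave at most one possible pair $\{u,v\}$. All pairs are matched with arcs by one radix sort. The rules are then applied in $O(m)$ total time.

Statement~2: This is clear for Rules~R1 and~R2. In Rule~R3, the vertices of $K$ admit $(e,\varnothing)$ and those of $N(K)$ do not. If $y$ has label $(e,\{u\})$, take $y'\in N(K)$ with label $(e,\{v\})$ and a shortest $yy'$-path in $G[K\cup\{y,y'\}]$.

Statement~3: Let $R$ be the given rung and $e$ its arc. By Rules~R1 and~R2 it has at least three links. The set $I$ of its links other than the ports lies in one component $K$ of narrow vertices. By Rule~R3, some vertex of $K\cup N(K)$ admits no position with arc $e$. Take a shortest path $Q$ through $K$ from $I$ to such a vertex $y$. All vertices of $Q-y$ admit $(e,\varnothing)$, so $y$ is not a link of $H-e$. Since $y$ admits no position with arc $e$, it has a neighbor $x'$ in another chunk.

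Apply Lemma~\ref{lem:bridge} to $R$, a rung through $x'$ in that chunk, and the path $Q+x'$. Unless we get a breach, we get a rung $R''$ with a port on $Q$. This port is wide, so it is $y$, and the arc of $R''$ is not $e$. Apply Lemma~\ref{lem:bridge} to $R$, $R''$, and $Q$. The interior of $Q$ is narrow, so we get a breach.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:decompose}]
Find the labels, let $B$ be the set of labeled vertices, and run two tests.

\emph{Test 1: no vertex has two distinct labels, and two vertices with labels $(e,\tau)$ and $(f,\sigma)$, where $e\ne f$, are adjacent if and only if $\tau\cap\sigma\ne\varnothing$.} Unwanted edges are found by a scan. To detect missing edges, count for each vertex with label $(e,\tau)$ and each $u\in\tau$ its neighbors whose label contains $u$ and has another arc, and compare with the number of all such vertices. So the test takes $O(m)$ time. If it fails, Lemma~\ref{lem:label}(2) gives rungs $R$ and $R'$, for distinct arcs, that share a link or violate Condition~M1. Then $R'$ is not a rung of $H^R$, and Lemma~\ref{lem:swap}(2) gives a breach.

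\emph{Test 2: for every component $C$ of $G-B$, the labels of $N(C)$ form a tame set.} This takes $O(m)$ time by Lemma~\ref{lem:tame}. If it fails, join two vertices with conflicting labels by a path through $C$. Lemmas~\ref{lem:label}(2) and~\ref{lem:bridge} give a breach or a rung with a port in $C$. That port is unlabeled, so Lemma~\ref{lem:label}(3) gives a breach.

Suppose that both tests succeed. Let $M=H^\dagger$. Put each vertex with label $(e,\tau)$ into $\eta(e)$, and into $\eta(e,u)$ for each $u\in\tau$. Put each component $C$ of $G-B$ into $\eta(e)$, $\eta(u)$, or $\eta(\Delta)$, according to the first of (a), (b), and~(c) in Lemma~\ref{lem:tame} that holds for the labels of $N(C)$. Conditions~E1 and~E2 hold by the two tests.

It remains to remove the tips. Let $z$ be a terminal, $\ell$ the leaf of its tip, and $e$ the only arc at $\ell$. The other end of the tip has degree two in $H$, so it is not a hub. Hence $z$ is a link of $H_e$, and the tip has label $(e,\{\ell\})$, which conflicts with all positions with other arcs. So $z\in\eta(e)$ whether or not $z$ is labeled, and $\eta(\ell)=\varnothing$. Deleting the tip and setting $\eta(e,\ell)=\{z\}$, for every $z\in Z$, preserves Conditions~E1 and~E2 and gives Condition~E3.
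\end{proof}

\section{Proving Lemma~\ref{lem:grow}}\label{sec:grow}

Section~\ref{sec:tree} constructs a search tree and a first skeleton. Section~\ref{sec:ears} enlarges the skeleton while discarding vertices, until every remaining ear uses a discarded vertex. No core is needed for these steps. Section~\ref{sec:dead} turns a crossing ear or tripod through a discarded vertex into a sapling.

\subsection{The search tree and the first skeleton}\label{sec:tree}

Root a spanning tree of $G$ at a tip by the following recursive search. To \emph{visit} a vertex $x$, first make all its neighbors that are not yet in the tree children of $x$, and then visit these children one by one. Write $x<y$ if $x$ is visited before $y$, and let $\pi(y)$ be the parent of $y$. Each vertex counts as its own ancestor and descendant. The tree has the following \emph{Properties~T}.
\begin{enumerate}[label=\emph{T\arabic*:},leftmargin=*]
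\item $\pi(y)$ is the earliest neighbor of $y$. Hence the tree path from a vertex to an ancestor is induced.
\item If $xy$ is an edge with $x<y$, then $\pi(y)$ is an ancestor of $x$.
\item If $y$ is adjacent to both $x$ and $\pi(x)$, then $\pi(y)$ is an ancestor of $\pi(x)$.
\end{enumerate}
Property~T1 holds by construction. Property~T2 follows from $\pi(y)\le x<y$, since the descendants of $\pi(y)$ form an interval of the order. For Property~T3, apply T1 to $x$ to get $\pi(x)<y$, and then apply T2.

For a nontree edge $xy$ with $x<y$, its \emph{owner} is the child of $\pi(y)$ that is an ancestor of $x$. The owner is a sibling of $y$. Each vertex keeps a list of the edges that it owns, sorted by their earlier ends. The tree and the lists take $O(m)$ time: when $x$ is visited, append $xy$ to the list of the child of $\pi(y)$ on the current search path.

A model is \emph{closed} if all ancestors of its links are links.

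\begin{lem}\label{lem:first}
We can find a sapling, or a closed skeleton in which the links at each nonleaf node include a vertex and its parent.
\end{lem}

\begin{proof}
Take the tips in the order $<$. Let $H$ start as the route formed by the tree path between the first two. For each further tip, let $Q$ be the tree path from it to its highest ancestor $y$ outside $E(H)$. All vertices of $Q$ are later than all links of $H$. By Property~T1, $y$ is the only vertex of $Q$ with a neighbor in $E(H)$. Test in $O(|N(y)|)$ time whether $N(y,H)=\delta(p)$ for a nonleaf end $p$ of the link $\pi(y)$. If so, add $Q$ as a path from $p$ to the leaf of the tip. If not, stop; Lemma~\ref{lem:probe} gives a sapling.
\end{proof}

\subsection{Adding ears}\label{sec:ears}

A vertex $y\notin E(H)$ is \emph{regular} for a skeleton $H$ if $N(y,H)=\delta(\tau)$ for a set $\tau$ of at most two nodes, which we call the \emph{feet} of $y$. Otherwise $y$ is \emph{irregular}. It is \emph{free} if $N(y,H)=\varnothing$. The feet are not leaves, and they are uniquely determined: the feet on any route are the node after the first link adjacent to $y$ and the node before the last one. If $y$ is regular for a skeleton $H'\supseteq H$, or is a link of $H'$, then $y$ is regular for $H$. Its feet in $H$ are those of its feet or ends in $H'$ that belong to $H$.

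The vertices outside $E(H)$ are \emph{live} or \emph{dead}, and initially all are live. A \emph{cleanup} first declares every live irregular vertex dead. Then, as long as a live free vertex has a dead neighbor, it is declared dead and stores a pointer to that neighbor. Dead vertices stay dead.

\medskip
\noindent\fbox{\emph{Subroutine B}}

\smallskip\noindent
Start with the skeleton $H$ of Lemma~\ref{lem:first}. Perform a cleanup at the start and after each added ear. Repeat the following until neither step applies.
\begin{enumerate}[label=\emph{Step B\arabic*:},leftmargin=*]
\item If some live vertex has two feet, add it to $H$ as an ear with one link.
\item Otherwise choose a link $c$ of $H$ whose list is nonempty, and remove the first edge $xy$ from the list, where $x<y$. If $x$ and $y$ are both live, add the ear with links $y,x,\pi(x),\dots,z$, where $z$ is the highest ancestor of $x$ outside $E(H)$. Possibly $z=x$.
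\end{enumerate}
The record in Lemma~\ref{lem:grow} consists of the pointers and of the time at which each vertex became dead or became a link.

\begin{lem}\label{lem:invariant}
Each path added in Step~B2 is an ear of live vertices. After each cleanup, $H$ is a closed skeleton, and every live vertex that is not free has its parent in $E(H)$.
\end{lem}

\begin{proof}
The second assertion holds initially by Lemma~\ref{lem:first} and Property~T3. Suppose that it holds before a step. A free vertex that stays live but ceases to be free acquires a new node as a foot. So it is adjacent to two consecutive links of the new ear. Step~B1 creates no node and adds a vertex whose parent is a link, so it preserves the assertion.

Consider Step~B2 with $x$ and $y$ live. A live vertex whose parent is not a link is free, so its parent is live because of the last cleanup. Hence $x,\pi(x),\dots,z$ are all live, and all but $z$ are free. They are proper descendants of $c$, since $c\in E(H)$ and $H$ is closed. The parents of $y$ and $z$ are links, and Step~B1 does not apply, so each of $y$ and $z$ has exactly one foot. By Property~T1, the parent of each is the earliest link at its foot. As $\pi(y)=\pi(c)$ while $\pi(z)$ is a descendant of $c$, the two feet are distinct. Moreover:
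\begin{itemize}
\item[$(**)$] No live descendant $k$ of $c$ with $k<x$ is adjacent to $y$.
\end{itemize}
Otherwise $ky$ would have preceded $xy$ in the list of $c$, and its removal would have made $y$ a link. By $(**)$ and Property~T1, the path $y,x,\dots,z$ is induced. So it is an ear, and adding it keeps $H$ closed.

Let $k$ be a live vertex outside the ear that is adjacent to two consecutive links of it. If these are a vertex and its parent, then $\pi(k)$ is a link of the new skeleton by Property~T3. Otherwise they are $x$ and $y$. If $k<x$, then $k$ is a descendant of $\pi(x)$ by Property~T2, contradicting $(**)$. So $x<k$, and $\pi(k)$ is an ancestor of $x$, hence a link of the new skeleton.
\end{proof}

\begin{lem}\label{lem:maximal}
Subroutine~B runs in $O(m)$ time. When it stops, every ear of $H$ has a link that is a dead vertex.
\end{lem}

\begin{proof}
We store the feet of each live vertex and, for each node, the live vertices having it as a foot. We also keep queues of candidates for the two steps. The initial feet of $y$ are computed in $O(|N(y)|)$ time. One foot must be an end of any chosen link of $N(y,H)$. If some link of $N(y,H)$ is not incident with that foot, then the other foot is one of its ends. Each of the at most four candidates is checked by counting.

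When an ear $Y$ is added, a live vertex is affected only if it has a neighbor on $Y$ or shares a foot with $Y$. Its new feet, or its irregularity, are determined in constant time from its old feet and its neighbors on $Y$; with more than four such neighbors it is irregular. A vertex that shares a foot with $Y$ but has no neighbor on $Y$ dies. So the update takes time proportional to the sum of the degrees in $G$ of the links of $Y$, plus the number of deaths. The rest of the cleanup scans the neighbors of each newly dead vertex once. Each vertex becomes a link or dies at most once, and each edge leaves a list at most once. The total time is $O(m)$.

Suppose that an ear $Y$ of the final skeleton has only live links. By Step~B1 it has at least two. For a live vertex $k$, let $\rho(k)$ be its lowest ancestor in $E(H)$. By Lemma~\ref{lem:invariant} and Property~T1, the values of $\rho$ at the first and last links of $Y$ are the earliest links at the two feet. These are distinct. Indeed, a link joining the feet is not a tip, so it has a parent, which is an earlier link at one of the feet.

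Hence $Y$ has consecutive links $x<y$ with $\rho(x)\ne\rho(y)$. Then $xy$ is a nontree edge; let $c$ be its owner. If $c\notin E(H)$, then $\rho(x)=\rho(c)=\rho(y)$, because $H$ is closed. So $c\in E(H)$, and $xy$ was removed from the list of $c$ while both ends were live. Step~B2 then made them links of $H$, a contradiction.
\end{proof}

\subsection{From a dead vertex to a sapling}\label{sec:dead}

The next lemma is the reason why the cleanups do no harm.

\begin{lem}\label{lem:dead}
Let $H_0\subseteq H_1$ be skeletons and let $k_0k_1\cdots k_r$ be a path of $G-E(H_0)$. Suppose that $k_0$ is irregular for $H_0$ and that $k_1,\dots,k_r$ are free for $H_0$. Suppose also that $k_r$ is the only link of $H_1$ on the path, and that its chunk in $H_1$ has no link of $H_0$. Then we can find a sapling.
\end{lem}

\begin{proof}
We have $r\ge1$, since an irregular vertex is not a link of $H_1$. We may assume that the path is induced. Arcs, chunks, and conflicts refer to $H_1$. Call an arc and its chunk \emph{old} if the chunk has a link of $H_0$, and \emph{new} otherwise. A route of $H_0$ that uses a link of a chunk traverses the chunk from one end of its arc to the other. So we may delete from the old chunks all links and nodes outside $H_0$, and $H_1$ remains a skeleton with the same core. Now $k_1,\dots,k_r$ have no neighbor in an old chunk. Let $S_0=N(k_0,H_0)$, which is nonempty.

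\emph{Claim: Let $S\subseteq E(H_1)$ satisfy $S\cap E(H_0)=S_0$. Then $S$ is not of the form $\delta(\{p,q\})$ and fits no new arc. If $S$ is wild and fits an old arc, then $S_0$ is wild.}

If the first statement failed, then $k_0$ would be regular for $H_0$. For the second, let $S$ be wild and fit an old arc $e$ with the set $\tau\subseteq e\setminus L$, which is nonempty. A route of $H_0$ through the chunk of $e$ has a link in $D(e,u)$ for each $u\in\tau$, and these links are in $S_0$. If $|\tau|=2$, they conflict. If $\tau=\{u\}$, then $S$ has a link in the chunk of $e$ that is not incident with $u$. This link is in $S_0$ and conflicts with all of $D(e,u)$. The claim follows.

\emph{Case 1: $S_0$ is tame.} The link $k_r$ conflicts with every link of $S_0$. So there is a shortest prefix $Y=k_0\cdots k_i$, with $i<r$, for which $S=N(Y,H_1)$ is wild. By the claim, Lemma~\ref{lem:sets} gives an $S$-fork or an $S$-claw. Suppose that the exceptional case of Lemma~\ref{lem:lift} occurs. Then the disjoint links $x$ and $x''$ both lie in $N(Y',H_1)$ for a proper prefix $Y'$ of $Y$. The link $x''$ has a neighbor among $k_1,\dots,k_i$, so it is in a new chunk. The tame set $N(Y',H_1)$ also contains $S_0$, so it meets two chunks and is a clique. This contradicts the disjointness of $x$ and $x''$. Hence Lemma~\ref{lem:lift} gives a sapling.

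\emph{Case 2: $S_0$ is wild.} Apply Lemma~\ref{lem:wild} to $H_1$ and $\{k_0\}$. By the claim, we get a sapling or an $e$-rung $R$ for an old arc $e$, where $k_0$ is a port of $R$ and its other links are in $H_0$. Since $k_r$ is free for $H_0$, it is not incident with an end of $e$. As $N(k_0,H_1)$ fits $e$, it does not contain $k_r$. So $r\ge2$.

Replace the chunk of $e$ by $R$ in both $H_0$ and $H_1$. This gives skeletons $H_0'\subseteq H_1'$ with the same new chunks. We have $N(k_1,H_0')=\{k_0\}$, so $k_1$ is irregular for $H_0'$, and $k_2,\dots,k_r$ are free for $H_0'$. Case~1 applies to $H_0'$, $H_1'$, and $k_1\cdots k_r$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:grow}]
Apply Lemma~\ref{lem:first} and, unless it gives a sapling, run Subroutine~B. Let $H$ be the final skeleton. We must turn a crossing ear or tripod $Y$ of $H$ into a sapling. Let $H_1=H+Y$ and find a core of $H_1$.

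No chunk $C$ of $H_1$ contains both a link of $Y$ and a link of $H$. Suppose otherwise. A route of $H$ traverses $C$, so both hubs of $C$ are nodes of $H$. Any new node of $Y$ in $C$ is then an inner node, and all its links are in $C$. It follows that $Y\subseteq C$. The set $V(C)\cap V(H)$ has rank at most two in $H$ and contains both ends of a link of $H$. By Lemma~\ref{lem:core}(2) it is confined in $H$. But it contains all feet of $Y$, a contradiction.

Since $Y$ contains an ear, one of its links is dead by Lemma~\ref{lem:maximal}. Let $H_0\subseteq H$ be the skeleton at the cleanup in which this vertex died. After a cleanup no live free vertex has a dead neighbor, so each pointer leads to a vertex that died in the same cleanup. Following the pointers gives a path from a vertex irregular for $H_0$ to a link of $Y$, on which all other vertices are free for $H_0$. All its vertices are dead, so none is a link of $H$. Truncate the path at its first link of $Y$ and apply Lemma~\ref{lem:dead}.
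\end{proof}

\section{Concluding remarks}\label{sec:conclusion}

Three-in-a-tree can be solved in linear time, for any number of terminals and with a certificate for either answer. If only the answer is wanted, the algorithm is short. It builds the first skeleton, runs Subroutine~B, computes one core, applies Rules~R, and runs the two tests of \S\ref{sec:label}. A sapling exists exactly when the construction of the first skeleton or one of the tests fails. The other procedures are executed only to extract the tree.

The reductions behind Theorem~\ref{thm:app} turn neighborhoods into cliques, so their auxiliary graphs can be dense even when $G$ is sparse. They also solve many similar instances from scratch. Since each instance is now solved in time linear in its size, further gains along this route have to come from the reductions.

\begin{thebibliography}{99}

\bibitem{Bienstock}
D.~Bienstock.
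On the complexity of testing for odd holes and induced odd paths.
\emph{Discrete Mathematics}, 90:85--92, 1991.

\bibitem{CL}
H.-C.~Chang and H.-I~Lu.
A faster algorithm to recognize even-hole-free graphs.
\emph{Journal of Combinatorial Theory, Series B}, 113:141--161, 2015.

\bibitem{CLL}
Y.-C.~Chiu, K.-Y.~Lai, and H.-I~Lu.
Improved algorithms for recognizing perfect graphs and finding shortest odd and even holes.
arXiv:2207.07613, 2022.

\bibitem{CCLMS}
M.~Chudnovsky, J.~Codsi, D.~Lokshtanov, M.~Milani\v{c}, and V.~Sivashankar.
Tree independence number V. Walls and claws.
arXiv:2501.14658, 2025.

\bibitem{CPPT}
M.~Chudnovsky, M.~Pilipczuk, M.~Pilipczuk, and S.~Thomass\'e.
Quasi-polynomial time approximation schemes for the maximum weight independent set problem in $H$-free graphs.
In \emph{Proceedings of SODA}, 2020. arXiv:1907.04585.

\bibitem{CS}
M.~Chudnovsky and P.~Seymour.
The three-in-a-tree problem.
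\emph{Combinatorica}, 30:387--417, 2010.

\bibitem{DP}
N.~Derhy and C.~Picouleau.
Finding induced trees.
\emph{Discrete Applied Mathematics}, 157:3552--3557, 2009.

\bibitem{DPT}
N.~Derhy, C.~Picouleau, and N.~Trotignon.
The four-in-a-tree problem in triangle-free graphs.
\emph{Graphs and Combinatorics}, 25:489--502, 2009.

\bibitem{GLMPPR}
P.~Gartland, D.~Lokshtanov, T.~Masa\v{r}\'{\i}k, M.~Pilipczuk, M.~Pilipczuk, and P.~Rz\c{a}\.{z}ewski.
Maximum weight independent set in graphs with no long claws in quasi-polynomial time.
arXiv:2305.15738, 2023.

\bibitem{GM}
C.~Gutwenger and P.~Mutzel.
A linear time implementation of SPQR-trees.
In \emph{Graph Drawing 2000}, LNCS 1984, pages 77--90, 2001.

\bibitem{Gyarfas}
A.~Gy\'arf\'as.
Problems from the world surrounding perfect graphs.
\emph{Zastosowania Matematyki}, 19:413--441, 1987.

\bibitem{HT}
J.~E.~Hopcroft and R.~E.~Tarjan.
Dividing a graph into triconnected components.
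\emph{SIAM Journal on Computing}, 2:135--158, 1973.

\bibitem{LLT}
K.-Y.~Lai, H.-I~Lu, and M.~Thorup.
Three-in-a-tree in near linear time.
In \emph{Proceedings of STOC}, 2020. Numbering follows arXiv:1909.07446.

\bibitem{LT}
W.~Liu and N.~Trotignon.
The $k$-in-a-tree problem for graphs of girth at least $k$.
\emph{Discrete Applied Mathematics}, 158:1644--1649, 2010.

\bibitem{Perfect}
H.~Perfect.
Applications of Menger's graph theorem.
\emph{Journal of Mathematical Analysis and Applications}, 22:96--111, 1968.

\bibitem{POS}
M.~Pilipczuk, P.~Ossona de Mendez, and S.~Siebertz.
Transducing paths in graph classes with unbounded shrubdepth.
arXiv:2203.16900, 2022.

\bibitem{Schmidt}
J.~M.~Schmidt.
A simple test on 2-vertex- and 2-edge-connectivity.
\emph{Information Processing Letters}, 113:241--244, 2013.

\end{thebibliography}
\end{document}
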